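\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{rmk}[dfn]{Remark}
\numberwithin{equation}{section}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\Log}{\operatorname{Log}}
\def\eps{\varepsilon}

\title{\bf Flag Poles and the Endpoint of Stein's Maximal Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the heat maximal function and the vertical Littlewood--Paley--Stein function near $L^1$. By erecting flag poles on the plane, we construct a complete surface of bounded geometry on which neither operator is of weak type $(1,1)$. Their weak type $(p,p)$ norms on this surface grow like $\log\frac1{p-1}$ and $(\log\frac1{p-1})^{1/2}$, respectively, as $p\downarrow1$. We prove that no manifold does worse. The upper bound for the maximal function holds for every symmetric Markov semigroup. It lowers the classical $L\log L$ condition for almost everywhere convergence to $L\log\log L$, up to a fourfold iterated logarithm, and we show that $\log\log$ cannot be replaced by a function of smaller order.
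\end{abstract}

\section{Introduction}\label{S:1}

Let $M$ be a complete Riemannian manifold with volume measure $m$ and heat semigroup $P_t=e^{t\Delta}$. Much of harmonic analysis on $M$ rests on the heat maximal function and the vertical Littlewood--Paley--Stein function,
$$
\MM f:=\sup_{t>0}|P_tf|,\qquad \HH f:=\Big(\int_0^\infty|\nabla P_tf|^2\,dt\Big)^{1/2}.
$$
Their basic $L^p$ theory needs no geometry. Stein's maximal theorem \cite{St} says that $\MM$ is bounded on $L^p$, $1<p\le\infty$, for every symmetric Markov semigroup. Coulhon, Duong and Li \cite{CDL} showed that $\HH$ is bounded on $L^p$, $1<p\le2$, on every complete manifold.

At $p=1$ the known results depend on heat kernel estimates. Both operators are of weak type $(1,1)$ under volume doubling and a Gaussian upper bound; for $\HH$ see \cite{CDL}. For $\MM$ the same is known in several non-doubling settings: the Ornstein--Uhlenbeck semigroup \cite{Sj}, symmetric spaces \cite{An}, the Laplacian with drift \cite{LSW}, and connected sums of Euclidean ends \cite{DLS}. Recently Chen, Jiang, Li and Li \cite{CJLL} proved the Coulhon--Duong conjecture: the Riesz transform is of weak type $(1,1)$ on \emph{every} complete non-compact manifold. This leaves the corresponding question for the other two operators.

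\begin{quote}
Are $\MM$ and $\HH$ of weak type $(1,1)$ on every complete manifold? If not, what is the best substitute?
\end{quote}

For general semigroups, the best estimate we know of comes from Rota's dilation theorem \cite{Ro}. It bounds the $L^p$ norm of $\MM$ by $p/(p-1)$ and gives almost everywhere convergence in $L\log L$; see \cite{Bu} and \cite[Chapter IV]{St}. In the other direction, Ornstein \cite{Or} constructed an abstract self-adjoint Markov operator whose powers diverge on an $L^1$ function, and Tao \cite{Ta} adapted the construction to free group actions.

In this paper we answer the first question in the negative for both operators, and we find the exact rate of failure. We measure it as follows.

\begin{dfn}\label{D:1.1}\rm
For $T\in\{\MM,\HH\}$, $N\ge1$ and $p>1$, let
$$
\kappa_T(N):=\sup_{0\ne f\in L^1,\ \|f\|_\infty\le N}\frac{m(Tf>1)}{\|f\|_1},\qquad
\|T\|_{p,\infty}:=\sup_{0\ne f\in L^p}\frac{m(Tf>1)^{1/p}}{\|f\|_p}.
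$$
\end{dfn}

By homogeneity, $\|T\|_{p,\infty}$ is the weak type $(p,p)$ norm of $T$. If $T$ is of weak type $(1,1)$, then $\kappa_T$ is bounded. We write $\Log s:=\max\{1,\log s\}$, and $\Log_k$ for its $k$-fold iterate. We also set
$$
\ell_p:=\log\frac{e}{p-1}\qquad\hbox{for }1<p\le2 .
$$

\begin{thm}\label{T:lower}
There is a smooth complete conformal metric on $\IR^2$, with bounded curvature and positive injectivity radius, for which neither $\MM$ nor $\HH$ is of weak type $(1,1)$. More precisely, there is $c>0$ such that for all large $N$ and all $p>1$ close to $1$,
\begin{align}
\kappa_\MM(N)&\ge c\,\Log_2N, & \|\MM\|_{p,\infty}&\ge c\,\ell_p,\label{e:1.1}\\
\kappa_\HH(N)&\ge c\,(\Log_2N)^{1/2}, & \|\HH\|_{p,\infty}&\ge c\,\ell_p^{1/2}.\label{e:1.2}
\end{align}
\end{thm}

The product with a flat torus gives such an example in each dimension $d\ge3$. The next theorem shows that all four rates are optimal.

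\begin{thm}\label{T:upper}
There is an absolute constant $C$ such that the following hold for $N\ge1$ and $1<p\le2$.
\begin{description}
\item{\rm (i)} For every symmetric Markov semigroup on a $\sigma$-finite measure space,
$$
\kappa_\MM(N)\le C\Log_2N\qquad\hbox{and}\qquad\|\MM\|_{p,\infty}\le C\ell_p .
$$
\item{\rm (ii)} On every complete Riemannian manifold,
$$
\kappa_\HH(N)\le C(\Log_2N)^{1/2}\qquad\hbox{and}\qquad\|\HH\|_{p,\infty}\le C\ell_p^{1/2}.
$$
\end{description}
\end{thm}

For comparison, Rota's theorem gives $\Log N$ and $(p-1)^{-1}$ in (i). For an abstract semigroup, suprema and limits in $t$ are taken along the rationals.

\begin{thm}\label{T:ae}
Let $\Phi(s):=s\,\Log_2s\,\Log_4s$.
\begin{description}
\item{\rm (i)} For every symmetric Markov semigroup and every $f$ with $\int\Phi(|f|)\,dm<\infty$,
\begin{equation}\label{e:1.3}
m(\MM f>\lambda)\le C\int\Phi(|f|/\lambda)\,dm\qquad\hbox{for all }\lambda>0,
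\end{equation}
and $P_tf\to f$ a.e.\ as $t\to0$.
\item{\rm (ii)} Let $\varphi:[0,\infty)\to[1,\infty)$ be continuous and non-decreasing, with $\varphi(s)=o(\log\log s)$ as $s\to\infty$. Then there are a symmetric Markov semigroup on a probability space and a function $F\ge0$ such that $\int F\varphi(F)\,dm<\infty$ and $\limsup_{t\to0}P_tF=\infty$ a.e.
\end{description}
\end{thm}

We do not know whether the factor $\Log_4$ in Theorem \ref{T:ae}(i) can be removed.

Our construction is based on an idea of Chen and Lou \cite{CL}. They attach a one-dimensional flag pole to a small disc in the plane. They observe that the signed distance to the foot of the pole is a one-dimensional diffusion, and they compute the heat flow by cutting each path when it first reaches the foot. We apply this to poles that carry a strong downward drift. (Drifts on such spaces were considered, for another purpose, in \cite{Lo}.) The signed radial process then reaches the foot at an almost deterministic time. A pole therefore converts an initial mass into a point source of heat that is switched on at a time of our choice. We realize the poles as thin hyperbolic cusps, which keeps the space smooth.

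With $4^n$ poles we imitate a line source that crosses the unit square along a Cantor staircase. On a fixed proportion of the square, order $n$ dyadic scales then contribute equally to $\MM f$ and to $(\HH f)^2$. The use of time delays to defeat a maximal inequality is due to Ornstein \cite{Or}; see also \cite{Ta}. Space-time Cantor sets are familiar in parabolic potential theory; see \cite{TW}.

The upper bound says that no better timing device exists. Analyticity shows that data bounded by $N$ cannot produce a peak of relative duration much less than $1/\log N$, except on a small set. So only about $\log\log N$ time scales matter. An energy argument shows that the total cost is at most a multiple of $\|f\|_1$ per scale.

Section \ref{S:2} collects the tools we need. Theorem \ref{T:upper} and inequality \eqref{e:1.3} are proved in Section \ref{S:3}. In Section \ref{S:4} we build the poles and study their signed radial process. Theorem \ref{T:lower} is proved in Section \ref{S:5}, and the proof of Theorem \ref{T:ae} is completed in Section \ref{S:6}.

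The letters $c$ and $C$ stand for positive absolute constants that may differ between occurrences. Constants with subscripts are fixed. We write $a\wedge b:=\min\{a,b\}$ and $a^+:=\max\{a,0\}$.

\section{Preliminaries}\label{S:2}

Let $(E,m)$ be a $\sigma$-finite measure space. By a \emph{symmetric Markov semigroup} we mean a strongly continuous semigroup $P_t=e^{-tA}$ of self-adjoint contractions on $L^2(E;m)$ such that $0\le f\le1$ implies $0\le P_tf\le1$. It extends to a semigroup of contractions on each $L^p$. Its Dirichlet form is
$$
\EE(f,g)=\lim_{h\downarrow0}h^{-1}\langle f-P_hf,g\rangle,\qquad f,g\in D(A^{1/2}).
$$
We abbreviate $\EE(f,f)$ to $\EE(f)$. On a manifold, $\EE(f)=\int|\nabla f|^2dm$.

We use two classical results.

\begin{prop}[Hopf, Dunford and Schwartz {\cite[Section VIII.7]{DS}}]\label{P:2.1}
For $f\in L^1$, the function $\cA f:=\sup_{T>0}T^{-1}\int_0^TP_t|f|\,dt$ satisfies $m(\cA f>\lambda)\le C\|f\|_1/\lambda$ for all $\lambda>0$.
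\end{prop}

\begin{prop}[Stein {\cite[Chapter III]{St}}, Cowling {\cite[Theorem 7]{Co}}]\label{P:2.2}
For $f\in L^2$ there is a version $u(z,x)$ of $e^{-zA}f(x)$ that is holomorphic in $\{{\rm Re}\,z>0\}$ for each $x$. The function $Sf(x):=\sup_{|\arg z|\le\pi/4}|u(z,x)|$ satisfies $\|Sf\|_2\le C\|f\|_2$. Moreover, $u(t,\cdot)\to f$ a.e.\ as $t\downarrow0$.
\end{prop}

The constants are absolute, since otherwise a direct sum of semigroups would violate the statements. We always use the above version and write $u_t=u(t,\cdot)$. The next lemma is a standard truncated energy estimate.

\begin{lem}\label{L:2.3}
If $0\le f\in L^2$ and $\Lambda>0$, then
$$
\int_0^\infty\EE(u_t\wedge\Lambda)\,dt\le\int f\,(f\wedge\Lambda)\,dm .
$$
\end{lem}

\begin{proof}
Put $w_t=u_t\wedge\Lambda$ and $v_t=u_t-w_t$. Both lie in the domain of $\EE$. On $\{v_t>0\}$ we have $w_t=\Lambda\ge P_hw_t$, so $\EE(w_t,v_t)\ge0$. Let $\Psi(s)=\int_0^s(r\wedge\Lambda)\,dr$. The derivative $\Psi'$ is Lipschitz, and $t\mapsto u_t$ is $C^1$ in $L^2$ for $t>0$. Hence
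$$
-\frac d{dt}\int\Psi(u_t)\,dm=\EE(w_t,u_t)\ge\EE(w_t).
$$
Now integrate in $t$ and use $0\le\Psi(s)\le s(s\wedge\Lambda)$.
\end{proof}

\section{Duration of Peaks and Upper Bound Estimates}\label{S:3}

We first estimate the set where the solution stays above $1$ for a prescribed fraction of the elapsed time.

\begin{prop}\label{P:3.1}
Let $0\le f\in L^1\cap L^2$ and let $n\ge1$ be an integer. Let $G_n$ be the set of $x$ for which there is $\tau>0$ such that $u(t,x)\ge1$ for all $t\in[(1-2^{-n})\tau,\tau]$. Then $G_n$ is contained in a set of measure at most $Cn\|f\|_1$.
\end{prop}

\begin{proof}
Put $w_t=u_t\wedge1$ and $v_t=u_t-w_t$. We split the increments of $w$ as
$$
w_{t+h}-w_t=D_{t,h}+B_{t,h},\qquad D_{t,h}:=w_{t+h}-P_hw_t,\quad B_{t,h}:=P_hw_t-w_t,
$$
using versions that are jointly measurable in $(t,h,x)$. Define
$$
Z(x):=\int_0^\infty\!\!\int_{2^{-n-1}t}^{t}\big(|D_{t,h}(x)|+nB_{t,h}(x)^2\big)\,\frac{dh}{h^2}\,dt .
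$$

\noindent{\it Step 1: $\|Z\|_1\le Cn\|f\|_1$.}
We have $P_hw_t\le u_{t+h}$ and $P_hw_t\le1$, so $D_{t,h}\ge0$. Also $D_{t,h}=P_hv_t-v_{t+h}$. With $V(t):=\|v_t\|_1\le\|f\|_1$, this gives
$$
\|D_{t,h}\|_1\le V(t)-V(t+h).
$$
In particular, $V$ is non-increasing. By Frullani's formula,
$$
\int_0^\infty\big(V(t)-V((1+\eta)t)\big)\frac{dt}t\le\|f\|_1\log(1+\eta)\le\eta\|f\|_1 .
$$
The substitution $h=\eta t$ now shows that the contribution of $D$ to $\|Z\|_1$ is at most
$$
\|f\|_1\int_{2^{-n-1}}^1\frac{d\eta}\eta\le(n+1)\|f\|_1 .
$$
For $B$, the spectral theorem gives
$$
\int_0^\infty\|B_{t,h}\|_2^2\,\frac{dh}{h^2}=\EE(w_t)\int_0^\infty\frac{(1-e^{-s})^2}{s^2}\,ds\le2\,\EE(w_t).
$$
By Lemma \ref{L:2.3}, the contribution of $B$ to $\|Z\|_1$ is at most $2n\|f\|_1$.

\smallskip
\noindent{\it Step 2: if $x\in G_n$ and $\cA f(x)\le1/10$, then $Z(x)\ge1/52$.}
Take $\tau$ as in the definition of $G_n$ and consider the disjoint intervals
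$$
I_k:=\big[(1-2^{-k})\tau,\ (1-\tfrac34\,2^{-k})\tau\big],\qquad1\le k\le n .
$$
Let $\alpha_k$ be the average of $t\mapsto w_t(x)$ over $I_k$. Then $\alpha_n=1$. Since $I_1=[\tau/2,5\tau/8]$, we have $\alpha_1\le5\cA f(x)\le1/2$.

Let $k<n$, $t\in I_k$ and $t+h\in I_{k+1}$. Then $\frac142^{-k}\tau\le h\le\frac582^{-k}\tau$. It follows that
$$
2^{-n-1}t\le h\le t\qquad\hbox{and}\qquad h^2\le13\,|I_k|\,|I_{k+1}| .
$$
The difference $\alpha_{k+1}-\alpha_k$ is the average of $D_{t,h}(x)+B_{t,h}(x)$ over these pairs $(t,t+h)$. Using $B\le nB^2+\frac1{4n}$, we obtain
$$
\frac12\le\sum_{k=1}^{n-1}(\alpha_{k+1}-\alpha_k)\le13\,Z(x)+\frac14 .
$$

By Step 2, $G_n\subset\{\cA f>1/10\}\cup\{Z\ge1/52\}$. Proposition \ref{P:2.1} and Step 1 finish the proof.
\end{proof}

The following inequality of Bernstein type shows that a peak cannot be very brief.

\begin{lem}\label{L:3.2}
Let $N\ge e$. Let $g$ be holomorphic in $\{{\rm Re}\,z>0\}$, non-negative on $(0,\infty)$, and bounded in modulus by $N$ on $\{|\arg z|\le\pi/4\}$. If $\sup_{t>0}g(t)>2$, then there is $\tau>0$ such that
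$$
g(t)\ge1\qquad\hbox{for }\Big(1-\frac1{32\log N}\Big)\tau\le t\le\tau .
$$
\end{lem}

\begin{proof}
Put $F(\zeta)=g(e^\zeta)$ and $\gamma=\sup_\IR F>2$. By the three lines theorem,
$$
|F(\xi+i\eta)|\le\gamma N^{4|\eta|/\pi}\le e\gamma\qquad\hbox{for }|\eta|\le\frac\pi{4\log N}.
$$
Cauchy's estimate gives $|F'|\le4\gamma\log N$ on $\IR$. Choose $\xi_0$ with $F(\xi_0)\ge3\gamma/4$. Then $F\ge\gamma/2>1$ on $[\xi_0-\delta,\xi_0]$, where $\delta=1/(16\log N)$. Take $\tau=e^{\xi_0}$ and note that $e^{-\delta}\le1-\delta/2$.
\end{proof}

\begin{thm}\label{T:3.3}
For every symmetric Markov semigroup and every $N\ge1$, we have $\kappa_\MM(N)\le C\Log_2N$.
\end{thm}

\begin{proof}
Replace $f$ by $2|f|$ and $N$ by $3N$. It then suffices to bound $m(\MM f>2)$ when $f\in L^1$, $0\le f\le N$ and $N\ge e$. By Proposition \ref{P:2.2},
$$
m(Sf>N)\le C\|f\|_2^2/N^2\le C\|f\|_1 .
$$
Let $n$ be the least integer with $2^n\ge32\log N$, so that $n\le C\Log_2N$. By Lemma \ref{L:3.2}, almost every point of $\{\MM f>2,\ Sf\le N\}$ lies in $G_n$. Now apply Proposition \ref{P:3.1}.
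\end{proof}

\begin{thm}\label{T:3.4}
For every symmetric Markov semigroup, \eqref{e:1.3} holds, and $\|\MM\|_{p,\infty}\le C\ell_p$ for $1<p\le2$.
\end{thm}

\begin{proof}
We may take $f\ge0$ and $\lambda=1$. We use the usual method for adding weak type estimates. For $j\ge1$ let
$$
f_j:=f\,{\bf 1}_{\{2^{j-1}\le\Log_2f<2^j\}},\qquad\lambda_j:=\frac1{4j^2},\qquad g_j:=\big((\MM f_j)\wedge1-\lambda_j\big)^+ .
$$
Since $f_j\le\exp\exp2^j$, Theorem \ref{T:3.3} gives $m(\MM f_j>s)\le C2^j\|f_j\|_1/s$ for $\lambda_j\le s\le1$. Integrating over $s$,
$$
\|g_j\|_1\le C2^j\log(4j^2)\,\|f_j\|_1\le C\int\Phi(f_j)\,dm .
$$
If $\MM f(x)>1$, then $\sum_j(\MM f_j(x))\wedge1\ge1$. As $\sum_j\lambda_j<1/2$, this forces $\sum_jg_j(x)\ge1/2$. Inequality \eqref{e:1.3} follows from Markov's inequality.

Now let $0\le f\in L^p$ and $N=\exp((p-1)^{-2})$, so that $\Log_2N\le2\ell_p$. If $s>N$ and $y=(p-1)\log s$, then $\log s\le y^2\le e^y=s^{p-1}$. Hence $\Phi(s)\le Cs^p$ for $s>N$. Write
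$$
f\le1+f{\bf 1}_{\{1<f\le N\}}+f{\bf 1}_{\{f>N\}} .
$$
Apply Theorem \ref{T:3.3} to the second term and \eqref{e:1.3} to the third. This gives
\begin{equation}\label{e:3.1}
m(\MM f>3)\le C\ell_p\|f\|_p^p,
\end{equation}
which implies the bound on $\|\MM\|_{p,\infty}$.
\end{proof}

Theorems \ref{T:3.3} and \ref{T:3.4} contain Theorem \ref{T:upper}(i).

\begin{proof}[Proof of Theorem \ref{T:upper}(ii)]
Since $\HH$ is sublinear, we may take $f\ge0$. We may also take $f\in L^1\cap L^\infty$. Indeed, if $f_k\to f$ in $L^p$, then $\nabla P_tf_k\to\nabla P_tf$ pointwise by interior parabolic estimates, and so $\HH f\le\liminf_k\HH f_k$.

Let $\Lambda\ge1$. For each $t$ we have $\nabla u_t=\nabla(u_t\wedge\Lambda)$ a.e.\ on $\{\MM f\le\Lambda\}$. Chebyshev's inequality and Lemma \ref{L:2.3} give
\begin{equation}\label{e:3.2}
m(\HH f>1)\le m(\MM f>\Lambda)+\int f\,(f\wedge\Lambda)\,dm .
\end{equation}
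If $f\le N$, the right side is at most $(C\Lambda^{-1}\Log_2N+\Lambda)\|f\|_1$, and we choose $\Lambda=(\Log_2N)^{1/2}$. By \eqref{e:3.1}, it is also at most $(C\ell_p\Lambda^{-p}+\Lambda^{2-p})\|f\|_p^p$. With $\Lambda=\ell_p^{1/2}$, this is at most $C\ell_p^{1/2}\|f\|_p^p$.
\end{proof}

\begin{rmk}\rm
Suppose $M$ has dimension $d\ge2$ and non-negative Ricci curvature. For $f\ge0$, the function $t^{d/2}u(t,x)$ is non-decreasing in $t$ by \cite{LY}. So $u(t_0,x)>e$ implies $u(\cdot,x)\ge1$ on $[t_0,(1+2/d)t_0]$. Proposition \ref{P:3.1} and \eqref{e:3.2} then bound the weak type $(1,1)$ norms of $\MM$ and $\HH$ by $C\log d$ and $C(\log d)^{1/2}$.

We recall that the bound $C\log d$ for $\MM$ on $\IR^d$ was announced by Spector and Stockdale in 2026. We quote this from memory and have not compared the proofs. We claim no novelty for that case.
\end{rmk}

\section{Signed Radial Process and Delayed Heat Sources}\label{S:4}

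Let $W$ be planar Brownian motion with generator $\Delta$. Put $q_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$ for $t>0$, and $q_t=0$ for $t\le0$. The notation $B(y,r)$ refers to Euclidean discs.

For a smooth function $\varrho>0$ on $\IR^2$, let $M_\varrho$ be the plane with the metric $\varrho\,|dx|^2$. Its volume is $m=\varrho\,dx$ and its Laplacian is $\varrho^{-1}\Delta$. So its Brownian motion $X$ is the time change of $W$ given by
\begin{equation}\label{e:4.1}
X_{A_s}=W_s,\qquad A_s:=\int_0^s\varrho(W_r)\,dr .
\end{equation}
By recurrence, $A_\infty=\infty$ almost surely.

We now define a \emph{flag pole} with foot $y\in\IR^2$, speed $b\ge100$ and delay $T\in[1,2]$. Put $\eps=b^{-2}$. Choose a smooth function $\phi:\IR\to(0,\infty)$ with
$$
\phi(r)=r+\eps\ \hbox{ for }r\ge0,\qquad\phi(r)=\eps e^{br}\ \hbox{ for }r\le-\eps,\qquad\frac\eps2\le\phi\le2\eps\ \hbox{ on }[-\eps,0].
$$
Define the signed radial coordinate $r=r(x)\in\IR$ on $\IR^2\setminus\{y\}$ by
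\begin{equation}\label{e:4.2}
|x-y|=\eps\exp\int_0^r\frac{ds}{\phi(s)},
\end{equation}
and put $\varrho(x)=\phi(r)^2/|x-y|^2$. If $\theta$ is the polar angle about $y$, then
$$
\varrho\,|dx|^2=dr^2+\phi(r)^2d\theta^2 .
$$
Outside $B(y,\eps)$ we have $r=|x-y|-\eps$ and $\varrho=1$. The part $\{r\le-\eps\}$ is a thin hyperbolic cusp.

We close the cusp by changing $\varrho$ in a small disc about $y$ contained in $\{r<-bT-2\}\cup\{y\}$. We do this so that $\varrho$ becomes smooth, positive and radial, and so that the area grows by at most $\eps$. The \emph{top} of the pole is the ring $R:=\{-bT-1\le r\le-bT\}$. We have
\begin{equation}\label{e:4.3}
m(B(y,\eps))\le2\pi\int_{-\infty}^0\phi\,dr+\eps\le2\eps,\qquad m(R)\ge2\pi\eps e^{-b(bT+1)}\ge e^{-3b^2}.
\end{equation}

As in \cite{CL}, the signed radial process $Y_t:=r(X_t)$ is a one-dimensional diffusion. By It\^o's formula, as long as $Y_t>-bT-2$,
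\begin{equation}\label{e:4.4}
dY_t=\sqrt2\,d\beta_t+\frac{\phi'}{\phi}(Y_t)\,dt,
\end{equation}
where $\beta$ is a standard linear Brownian motion. The drift is $1/(Y_t+\eps)$ on the plane and $b$ on the cusp.

\begin{prop}\label{P:4.1}
Let $b\ge100$ and $k\le\sqrt b$. Let $y_1,\dots,y_k\in[0,1]^2$ be at mutual distance greater than $2\eps$, and let $T_1,\dots,T_k\in[1,2]$. Let $\varrho>0$ be smooth on $\IR^2$. Assume that on each $B(y_i,\eps)$ it defines a flag pole with foot $y_i$, speed $b$, delay $T_i$ and top $R_i$, and that $\varrho=1$ on the rest of $B(0,b)$. On $M_\varrho$ put
$$
f:=\frac1k\sum_{i=1}^k\frac{{\bf 1}_{R_i}}{m(R_i)},\qquad u(t,x):=P_tf(x),\qquad U(t,x):=\frac1k\sum_{i=1}^kq_{t-T_i}(x-y_i).
$$
If $\eps<\delta\le1/2$, $t\in[1,2]$, $x\in[0,1]^2$ and $\min_i|x-y_i|\ge2\delta$, then
$$
|u-U|(t,x)+|\nabla u-\nabla U|(t,x)\le C\delta^{-7}b^{-1/2}.
$$
\end{prop}

\begin{proof}
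Let $D:=B(0,b)\setminus\bigcup_i\overline{B(y_i,\eps)}$. We first prove that
\begin{equation}\label{e:4.5}
\Big|\iint\psi\,(u-U)\,dx\,dt\Big|\le Cb^{-1/2}\|\psi\|_{C^1}\qquad\hbox{for }\psi\in C_c^1((0,3)\times D).
\end{equation}
Let $\IE_i$ denote expectation for $X$ started from the normalized volume on $R_i$. The semigroup is symmetric and $m=dx$ on $D$, so
$$
\iint\psi u\,dx\,dt=\frac1k\sum_i\IE_i\int_0^\infty\psi(t,X_t)\,dt .
$$
Fix $i$, and let $Y$ be the signed radial process of the $i$-th pole.

\smallskip
\noindent{\it Step 1: the descent.}
Let $\sigma$ be the exit time of $Y$ from $(-bT_i-2,-\eps)$. By \eqref{e:4.4}, up to time $\sigma$ the process $Y$ coincides with $Y_0+\sqrt2\beta_t+bt$. The latter process ever reaches $Y_0-1$ with probability $e^{-b}$. Its hitting time of $-\eps$ has mean $a/b$ and variance $2a/b^3$, where $a=-\eps-Y_0$ satisfies $|a-bT_i|\le1$. By Chebyshev's inequality, outside an event of probability at most $C/b$,
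\begin{equation}\label{e:4.6}
Y_\sigma=-\eps\qquad\hbox{and}\qquad|\sigma-T_i|\le b^{-1/2}.
\end{equation}
Put $z=X_\sigma$. When \eqref{e:4.6} holds, \eqref{e:4.2} gives $e^{-2}\eps\le|z-y_i|\le\eps$. Hence $|z-y_j|\ge\eps/8$ for every $j$.

\smallskip
\noindent{\it Step 2: the motion after the descent.}
By \eqref{e:4.1} and the strong Markov property,
$$
X_{\sigma+A'_s}=z+W'_s,\qquad A'_s=\int_0^s\varrho(z+W'_r)\,dr,
$$
where $W'$ is a planar Brownian motion from $0$, independent of the past.

Assume \eqref{e:4.6}. All the discs $B(y_j,\eps)$ lie within distance $2$ of $z$, and $\int_0^4q_s(\xi)\,ds\le C\log(4/|\xi|)$ for $|\xi|\le2$. The function $\log(4/|z-\cdot|)$ is superharmonic. So its average over any circle centered at $y_j$ is at most $\log(4/|z-y_j|)\le\log(32/\eps)$. Since $\varrho$ is radial in each disc, \eqref{e:4.3} gives, conditionally on the past,
$$
\IE\int_0^4\big(|\varrho-1|{\bf 1}_{B(0,b)}\big)(z+W'_s)\,ds\le Ck\eps\log(32/\eps)\le C/b .
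$$
The probability that $z+W'$ leaves $B(0,b)$ before time $4$ is at most $C/b^2$. Therefore, outside an event of probability at most $Cb^{-1/2}$, we have both \eqref{e:4.6} and
\begin{equation}\label{e:4.7}
\sup_{s\le4}|A'_s-s|\le b^{-1/2}.
\end{equation}

Before time $\sigma$ the process is outside $D$, and $\varrho=1$ on $D$. So when \eqref{e:4.6} and \eqref{e:4.7} hold,
$$
\int_0^\infty\psi(t,X_t)\,dt=\int_0^4\psi(\sigma+A'_s,\,z+W'_s)\,ds .
$$
This differs by at most $Cb^{-1/2}\|\psi\|_{C^1}$ from
$$
J:=\int_0^4\psi(T_i+s,\,y_i+W'_s)\,ds .
$$
On the exceptional event, both $\int_0^\infty\psi(t,X_t)\,dt$ and $J$ are bounded by $4\|\psi\|_\infty$ in absolute value. Finally,
$$
\IE_iJ=\iint\psi(t,x)\,q_{t-T_i}(x-y_i)\,dx\,dt .
$$
Averaging over $i$ proves \eqref{e:4.5}.

\smallskip
\noindent{\it Step 3: the pointwise estimate.}
Fix $\chi\in C_c^\infty((-1,1)\times B(0,1))$ equal to $1$ near the origin. If $v$ solves the Euclidean heat equation in this cylinder, then
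$$
\chi v=q*\big(v\,(\partial_t+\Delta)\chi-2\,{\rm div}(v\nabla\chi)\big),
$$
with convolution in space and time. The kernel $q$ is smooth away from the origin, and the derivatives of $\chi$ vanish near the origin. Hence $v(0,0)$ and $\nabla v(0,0)$ are integrals of $v$ against fixed smooth functions with compact support in the cylinder.

The function $u-U$ solves the Euclidean heat equation in $(t-\delta^2,t+\delta^2)\times B(x,\delta)$, which is contained in $(0,3)\times D$. By parabolic scaling, its value and gradient at $(t,x)$ are integrals of $u-U$ against test functions of $C^1$ norm at most $C\delta^{-7}$. Now apply \eqref{e:4.5}.
\end{proof}

\section{Lower Bound Estimates}\label{S:5}

\subsection{A square with $4^n$ flag poles}

Fix $n\ge1$ and divide $[0,1)^2$ into $4^n$ dyadic squares $Q$ of side $2^{-n}$, with centers $y_Q$. Let $a_1(Q),\dots,a_n(Q)\in\{0,1\}$ be the first $n$ binary digits of the first coordinate of $y_Q$. Put
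$$
s(Q):=\sum_{j=1}^na_j(Q),\qquad T_Q:=1+\sum_{j=1}^na_j(Q)4^{-j},\qquad U(t,x):=4^{-n}\sum_Qq_{t-T_Q}(x-y_Q).
$$
The delay $T_Q$ depends only on the column of $Q$, and it increases strictly from left to right. For each $j$ with $a_j(Q)=1$, let
$$
\tau_j:=1+\sum_{i<j}a_i(Q)4^{-i},\qquad J_j(Q):=\big[\tau_j+\tfrac124^{-j},\ \tau_j+4^{-j}\big].
$$
For fixed $Q$, these intervals are disjoint and contained in $[1,T_Q]$.

\begin{lem}\label{L:5.1}
There is an absolute constant $c_1>0$ such that for every $Q$ and every $x\in Q$:
\begin{description}
\item{\rm (i)} $U(T_Q,x)\ge c_1s(Q)$;
\item{\rm (ii)} $-\partial_{x_1}U(t,x)\ge c_12^j$ whenever $a_j(Q)=1$ and $t\in J_j(Q)$.
\end{description}
\end{lem}

\begin{proof}
Suppose $a_j(Q)=1$. Consider the dyadic square of side $2^{-j}$ that contains $Q$, and let $S_j$ be its left neighbor. The first coordinate on $S_j$ begins with the digits $a_1(Q),\dots,a_{j-1}(Q),0$. Hence the squares $S_j$ are disjoint. Each $S_j$ contains $4^{n-j}$ small squares $Q'$, and these satisfy
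$$
\tau_j\le T_{Q'}\le\tau_j+\tfrac134^{-j},\qquad|x-y_{Q'}|\le3\cdot2^{-j}.
$$
If $t\in J_j(Q)$ or $t=T_Q$, then $\frac164^{-j}\le t-T_{Q'}\le\frac434^{-j}$, and therefore
\begin{equation}\label{e:5.1}
q_{t-T_{Q'}}(x-y_{Q'})\ge c\,4^j .
\end{equation}
So each $S_j$ contributes at least $c$ to $U(T_Q,x)$. This proves (i).

For (ii), we have
$$
-\partial_{x_1}U(t,x)=4^{-n}\sum_{Q':\,T_{Q'}<t}\frac{(x-y_{Q'})_1}{2(t-T_{Q'})}\,q_{t-T_{Q'}}(x-y_{Q'}).
$$
Since $t\le T_Q$, every $Q'$ in this sum lies in a column to the left of $Q$. So all the terms are positive, and we may keep only those with $Q'\subset S_j$. The average of $(x-y_{Q'})_1$ over these squares is at least $2^{-j-1}$. By \eqref{e:5.1}, their contribution is at least $c\,4^{-j}\cdot2^{-j}\cdot4^j\cdot4^j=c\,2^j$.
\end{proof}

Let $b_n:=K2^{14n}$, where $K\ge100$ is an absolute constant chosen below. At each $y_Q$ erect a flag pole with speed $b_n$ and delay $T_Q$. Let $\varrho_n$ be the resulting conformal factor, equal to $1$ off the poles, and let $f_n$ be the function $f$ of Proposition \ref{P:4.1}. By \eqref{e:4.3},
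\begin{equation}\label{e:5.2}
\|f_n\|_1=1,\qquad0\le f_n\le N_n:=e^{3b_n^2},\qquad\log\log N_n\le Cn .
\end{equation}

\begin{prop}\label{P:5.2}
There are absolute constants $K$ and $c_2>0$, and sets $E_n\subset[0,1]^2$, with the following property. On every surface $M_\varrho$ such that $\varrho=\varrho_n$ on $B(0,b_n)$, we have $m(E_n)\ge1/3$ and
$$
\sup_{1\le t\le2}P_tf_n>c_2n,\qquad\HH f_n>c_2\sqrt n\qquad\hbox{on }E_n .
$$
\end{prop}

\begin{proof}
Let $\delta=2^{-n-3}$. Let $E_n$ be the union of the sets $Q\setminus B(y_Q,2\delta)$ over all $Q$ with $s(Q)\ge n/2$. At least half of the squares qualify, and $\varrho=1$ on $E_n$. So $m(E_n)\ge\frac12(1-\frac\pi{16})\ge\frac13$.

Proposition \ref{P:4.1} applies with $k=4^n$ at every point of $[1,2]\times E_n$. Its error term is $C2^{21}K^{-1/2}$. Fix $K$ so that this is at most $c_1/4$. For $x\in E_n\cap Q$, Lemma \ref{L:5.1} then gives
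$$
P_{T_Q}f_n(x)\ge\frac{c_1n}2-\frac{c_1}4\ge\frac{c_1n}4
$$
and
$$
\HH f_n(x)^2\ge\sum_{j:\,a_j(Q)=1}|J_j(Q)|\,(c_12^{j-1})^2=\frac{c_1^2\,s(Q)}8\ge\frac{c_1^2n}{16}.
$$
Take $c_2=c_1/5$.
\end{proof}

\subsection{A single surface}

\begin{proof}[Proof of Theorem \ref{T:lower}]
The surface $M_{\varrho_n}$ is Euclidean outside $B(0,2)$. So it is complete, with bounded curvature and positive injectivity radius. Choose $L_n\ge1$ so large that, after all lengths are multiplied by $L_n$, the curvature is at most $1$ in absolute value and the injectivity radius is at least $1$.

Choose points $z_n$ so that the discs $B(z_n,L_nb_n)$ are disjoint. Define
$$
\varrho(x):=\varrho_n\big((x-z_n)/L_n\big)\quad\hbox{on }B(z_n,L_nb_n),
$$
and $\varrho:=1$ elsewhere. Each closed geodesic unit ball of $M_\varrho$ is isometric to such a ball in $\IR^2$ or in one of the rescaled surfaces. Hence $M_\varrho$ is complete, with bounded curvature and positive injectivity radius.

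The map $x\mapsto z_n+L_nx$ is a homothety onto $M_\varrho$ from a surface to which Proposition \ref{P:5.2} applies. Homotheties commute with $\MM$ and $\HH$ and multiply volumes by a constant. So they preserve the quantities in Definition \ref{D:1.1}.

For large $n$, the functions $f_n/(c_2n)$ and $f_n/(c_2\sqrt n)$ are bounded by $N_n$. Testing with them gives, on $M_\varrho$,
$$
\kappa_\MM(N)\ge\frac{c_2n}3,\qquad\kappa_\HH(N)\ge\frac{c_2\sqrt n}3\qquad\hbox{whenever }N_n\le N .
$$
By \eqref{e:5.2}, $\|f_n\|_p\le N_n^{1-1/p}$. The same test functions therefore give
$$
\|\MM\|_{p,\infty}\ge\frac{c_2n}{3e},\qquad\|\HH\|_{p,\infty}\ge\frac{c_2\sqrt n}{3e}\qquad\hbox{whenever }\log N_n\le\frac1{p-1}.
$$
In each case take the largest admissible $n$. By \eqref{e:5.2}, we have $n\ge c\Log_2N$ in the first case and $n\ge c\,\ell_p$ in the second. This proves \eqref{e:1.1} and \eqref{e:1.2}.
\end{proof}

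\begin{rmk}\rm
The horizontal function $g(f):=(\int_0^\infty t|\partial_tP_tf|^2dt)^{1/2}$ also fails to be of weak type $(1,1)$ on this surface. Indeed, $P_Tf=T^{-1}\int_0^T(P_tf+t\,\partial_tP_tf)\,dt$ gives $\MM f\le\cA f+g(f)$, and $\cA$ is of weak type $(1,1)$.
\end{rmk}

\section{Almost Everywhere Convergence}\label{S:6}

\begin{proof}[Proof of Theorem \ref{T:ae}]
(i) Inequality \eqref{e:1.3} was proved in Theorem \ref{T:3.4}. Put $h_k=f{\bf 1}_{\{|f|>k\}}$. Since $f-h_k\in L^2$, Proposition \ref{P:2.2} gives
$$
\limsup_{t\to0}|P_tf-f|\le\MM h_k+|h_k|\qquad\hbox{a.e.}
$$
For fixed $\lambda>0$, the ratio $\Phi(s/\lambda)/\Phi(s)$ is bounded in $s$. By \eqref{e:1.3} and dominated convergence, the right side tends to $0$ in measure as $k\to\infty$.

(ii) Extend $\varrho_n$ periodically from the square $[-2b_n,2b_n]^2$. Let $\Omega_n$ be the quotient torus, $V_n\ge1$ its volume, and $\nu_n$ its normalized volume measure. Regard $f_n$ and $E_n$ as a function and a set on $\Omega_n$. The periodic lift of $f_n$ dominates $f_n$. So Proposition \ref{P:5.2} gives, on $\Omega_n$,
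$$
\int f_n\,d\nu_n=\frac1{V_n},\qquad\nu_n(E_n)\ge\frac1{3V_n},\qquad\sup_{1\le t\le2}P_tf_n>c_2n\ \hbox{ on }E_n .
$$

By \eqref{e:5.2}, $\varphi(N_n)=o(n)$. For each $j\ge1$ choose $n_j\ge j$ with $j\,\varphi(N_{n_j})\le2^{-j}n_j$. Take $\lceil V_{n_j}\rceil$ copies of $(\Omega_{n_j},\nu_{n_j})$, and on each of them run Brownian motion at $j$ times its usual speed. Let $(E,m)$ be the product of all these probability spaces, over all $j$, and let $P_t$ be the product semigroup. It is a symmetric Markov semigroup.

For a factor $\alpha$ in the $j$-th group, let $g_\alpha$ be the function $(j/n_j)f_{n_j}$ of that coordinate. Let $\Gamma_\alpha$ be the event that this coordinate lies in $E_{n_j}$. Put $F:=\sup_\alpha g_\alpha$. Then
$$
\int F\varphi(F)\,dm\le\sum_\alpha\int g_\alpha\varphi(g_\alpha)\,dm\le\sum_j\frac{\lceil V_{n_j}\rceil}{V_{n_j}}\cdot\frac{j\,\varphi(N_{n_j})}{n_j}\le2 .
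$$
The events $\Gamma_\alpha$ are independent, and the probabilities in each group add up to at least $1/3$. By the Borel--Cantelli lemma, almost every point lies in events $\Gamma_\alpha$ from infinitely many groups. For $\alpha$ in the $j$-th group,
$$
\sup_{t\le2/j}P_tF\ge\sup_{t\le2/j}P_tg_\alpha>c_2j\qquad\hbox{a.e.\ on }\Gamma_\alpha .
$$
Hence $\limsup_{t\to0}P_tF=\infty$ a.e.
\end{proof}

\end{document}
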